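\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\mf{\mathfrak}\def\ve{\varepsilon}
\def\cS{\mathcal S}\def\cN{\mathcal N}\def\cT{\mathcal T}\def\cG{\mathcal G}\def\cE{\mathcal E}
\def\Ad{\operatorname{Ad}}\def\ad{\operatorname{ad}}\def\dis{\operatorname{dis}}
\def\vol{\operatorname{vol}}\def\PSL{\operatorname{PSL}}\def\bo{\bar\omega}

\title{Slow entropy and the transition from flexibility to rigidity\\ for orbit equivalences of unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

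\begin{document}
\maketitle

\begin{abstract}
We study orbit equivalences between unipotent flows on finite volume quotients of simple Lie groups. Any two such flows are orbit equivalent, while, apart from horocycle flows, they are Kakutani equivalent only for algebraic reasons. We show that slow entropy locates the transition between these two behaviors. For groups of real rank at least two and flows of slow entropy $h+2$, every orbit equivalence that distorts orbit segments with exponent less than $h$ is affine up to a displacement along orbits. If any exponent larger than $h$ is allowed, all such flows are orbit equivalent. As a corollary, rigidity holds for $L^p$ orbit equivalence for all $p>h^{-1/2}$, and fails for all $p<1/h$.
\end{abstract}

\section{Introduction}

Slow entropy was introduced by Katok and Thouvenot \cite{KT} to distinguish actions of zero entropy. It was computed for unipotent flows in \cite{KVW1} and for abelian unipotent actions in \cite{KKVW1}. In this paper we show that it measures how much the orbits of a unipotent flow must be scrambled before the flow forgets the homogeneous space it came from.

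Two extreme cases are understood. By Dye's theorem \cite{Dye}, applied to cross-sections, all free ergodic flows are orbit equivalent. At the other end, measurable isomorphisms of unipotent flows are affine \cite{R4,W}. Lindenstrauss and Wei \cite{LW} extended this to Kakutani equivalence, for flows that are not loosely Kronecker. See \cite{R2,KVW2} for earlier work and \cite{NW,KKVW2} for recent developments.

Quantitative orbit equivalence \cite{DKLT} interpolates between these cases by asking that the cocycles lie in $L^p$. For transformations, $p=1$ forces flip conjugacy \cite{Bel}. For $p<1$ entropy is still preserved \cite{KL}, but the other known results point to flexibility. Flip conjugacy is not forced \cite{CJLT}, and Kakutani equivalence is not forced when $p<1/2$ \cite{Cor}. Any two odometers \cite{NP}, and even any two rank one systems \cite{CP}, are $L^p$ orbit equivalent for all $p<1$. In particular, slow entropy is not an invariant in general. We will see that among unipotent flows rigidity survives below $p=1$, and in fact for arbitrarily small $p$ once the slow entropy is large.

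Throughout, a \emph{unipotent flow} is the action of $u_t=\exp(tE)$ on $X=G/\Gamma$ with its Haar probability measure $\mu$. Here $G$ is a connected noncompact simple Lie group with trivial center, $\Gamma$ is a lattice, and $E\ne0$ is a nilpotent element of $\mf g=\operatorname{Lie}(G)$. If $\ad_E$ has Jordan blocks of sizes $m_i$, the polynomial slow entropy is $h_{\mf u}=\sum_i\binom{m_i}2$ \cite{KVW1,KKVW1}. We put
\[h=h_{\mf u}-2.\]
Given two unipotent flows, we distinguish their data by an index $i=1,2$. An orbit equivalence $\psi:X_1\to X_2$ is \emph{algebraic} if $\psi(x)=u_{f(x)}\varphi(x)$ almost everywhere, where $f$ is measurable and $\varphi$ is an affine isomorphism with $\varphi\circ u_t=u_{\lambda t}\circ\varphi$ for some $\lambda\neq 0$. Affine means that $\varphi(g\Gamma_1)=g_0\Psi(g)\Gamma_2$ for an isomorphism $\Psi:G_1\to G_2$ taking $\Gamma_1$ onto $\Gamma_2$.

To measure scrambling, take an orbit segment of length $r$, map it to the other flow, fill in the image to an orbit segment, and map that segment back. The \emph{distortion} $\dis(\psi)$ is, roughly, the least $\theta$ such that the result has diameter at most $r^\theta$, when a set of small measure is ignored (Definition \ref{def:dis}). Kakutani equivalences have distortion $1$. We prove:

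\begin{theorem}\label{thm:main}
Consider two unipotent flows for which $G_1$ and $G_2$ have real rank at least two.
\begin{enumerate}[(1)]
\item Every orbit equivalence $\psi$ with $\dis(\psi)<\min(h_1,h_2)$ is algebraic.
\item For every $\theta>\max(h_1,h_2)$ there is a measure preserving $L^{1/\theta}$ orbit equivalence $\psi$ with $\dis(\psi)\le\theta$.
\end{enumerate}
\end{theorem}

For example, let the same subgroup $u_t$ act on $G/\Gamma_1$ and $G/\Gamma_2$, with non-isomorphic lattices. Then the infimum of the distortions of all orbit equivalences between the two flows is exactly $h$. Since an $L^p$ orbit equivalence with $p\le1$ has distortion at most $p^{-2}$, we obtain the first part of the following theorem.

\begin{theorem}\label{thm:Lp}
If $G_1$ and $G_2$ have real rank at least two, put
\[p_0=\frac1{\max(h_1,h_2)},\qquad p_1=\frac1{\sqrt{\min(h_1,h_2)}}.\]
Then the two flows are $L^p$ orbit equivalent for every $p<p_0$, and for $p>p_1$ every $L^p$ orbit equivalence between them is algebraic. If we assume only that neither group is $\PSL(2,\R)$, the same holds for some $0<p_0\le p_1<1$.
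\end{theorem}

\begin{remark}
The threshold is sharp for distortion, but we do not determine what happens for $L^p$ orbit equivalence when $1/h\le p\le h^{-1/2}$. We expect the critical value to be $1/h$. We also do not treat actions of $\R^k$ with $k\ge2$.
\end{remark}

The outline of the rigidity proof comes from Ratner \cite{R3} and Lindenstrauss--Wei \cite{LW}. One shows that $\psi$ respects the Kakutani--Bowen balls of \cite{KVW2}, deduces that it is compatible with the normalizer of the flow, and renormalizes. Their arguments use that $\psi$ is monotone and asymptotically linear on orbits, and neither holds here. Two new ingredients take the place of these properties.

The first is a sharp lower bound for return times to Kakutani--Bowen balls (Proposition \ref{prop:NR}). Temperedness bounds the expected number of returns, in the spirit of Sarnak and Xue \cite{SX}, and a perturbation in the centralizer of the flow then eliminates them. Combined with a gap argument of the kind used in \cite{R2,R3}, this shows that $\psi$ is H\"older, in a transverse sense, on a large set. H\"older control is too weak for the renormalization of \cite{LW}. The second ingredient is a pigeonhole argument along the opposite horocycle flow (Lemma \ref{lem:exp}), which tolerates the loss.

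The orbit equivalences in Theorem \ref{thm:main}(2) come from a quantitative version of Dye's construction, as in \cite{DKLT,KL}. They respect towers along a lacunary sequence of scales, an idea that goes back to Vershik \cite{V}. The same methods measure the distance to the loosely Kronecker class.

\begin{theorem}\label{thm:LK}
If $G$ has real rank at least two, the infimum of $\dis(\psi)$ over all orbit equivalences $\psi$ from a given unipotent flow on $G/\Gamma$ to loosely Kronecker flows is $h$.
\end{theorem}

\subsection*{Plan of the paper}
Sections \ref{sec:OE}--\ref{sec:dis} contain the definitions, and Section \ref{sec:prelim} contains preliminaries. Return times are estimated in Section \ref{sec:NR}. Section \ref{sec:holder} establishes the H\"older property and Section \ref{sec:rigid} proves rigidity. Section \ref{sec:flex} constructs orbit equivalences and completes the proofs of the three theorems. Examples are in Section \ref{sec:ex}, and Appendix \ref{app} collects general facts on orbit equivalences.

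\subsection{Orbit equivalences}\label{sec:OE}
Let $(X_i,\mu_i,u_t)$, $i=1,2$, be ergodic flows. An \emph{orbit equivalence} is a Borel bijection $\psi$, between invariant conull sets on which the flows are free, that maps orbits onto orbits. We require $\psi$ and $\psi^{-1}$ to preserve null sets, both for the measures $\mu_i$ and for Lebesgue measure on each orbit. The \emph{cocycle} $\alpha$ and the \emph{Jacobian} $J$ of $\psi$ are defined by
\[\psi(u_tx)=u_{\alpha(t,x)}\psi(x),\qquad |\alpha(I,x)|=\int_IJ(u_tx)\,dt\quad(I\subset\R\text{ Borel}).\]
We call $\psi$ an \emph{$L^p$ orbit equivalence} if $\sup_{|t|\le1}\int|\alpha(t,x)|^pd\mu_1<\infty$, and the same holds for $\psi^{-1}$.

\subsection{Distortion}\label{sec:dis}
For $K\subset X_1$ and $r\geq1$, let $\omega_K(r),\bo_K(r)\in[r,\infty]$ be the least numbers such that, whenever $x,u_tx\in K$,
\[|t|\le r\ \Rightarrow\ |\alpha(t,x)|\le\omega_K(r),\qquad |\alpha(t,x)|\le r\ \Rightarrow\ |t|\le\bo_K(r).\]

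\begin{definition}\label{def:dis}
The \emph{distortion} $\dis(\psi)$ is the infimum of those $\theta$ for which there are $\kappa_0>0$ and sets $K$ of measure arbitrarily close to $1$ with
\begin{equation}\label{eq:dis}
\omega_K\big(r^{\kappa_0}\bo_K(r)\big)+\bo_K\big(r^{\kappa_0}\omega_K(r)\big)=O(r^\theta)\qquad(r\to\infty).
\end{equation}
\end{definition}

\section{Preliminaries on unipotent flows}\label{sec:prelim}

The letters $C$ and $c$ denote large and small positive constants, which may change from line to line. We write $\lesssim$ and $\asymp$ for inequalities and equalities up to constant factors. The stabilizer of $x\in X$ is $\Gamma_x$. We put $U=\{u_t\}$, and let $N$ be the identity component of the normalizer of $U$.

\subsection{$\mf{sl}_2$-triples and adapted metrics}\label{sec:metrics}
Complete $E$ to a triple with $[A,E]=2E$, $[A,V]=-2V$ and $[E,V]=A$. Put $v_r=\exp(rV)$ and $a_q=\exp(\frac12(\log q)A)$. Then $a_qu_ta_q^{-1}=u_{qt}$, and for $1+rt>0$,
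\begin{equation}\label{eq:sl2}
u_tv_r=v_{r/(1+rt)}\,a_{(1+rt)^2}\,u_{t/(1+rt)}.
\end{equation}
Let $\mf z$ be the centralizer of the triple, let $\mf l=\operatorname{span}(E,A,V)\oplus\mf z$, and let $L$ be the corresponding closed connected subgroup. The Killing orthogonal complement of $\mf l$ is $\mf r=\bigoplus_{m\ge1}\mf r_m$, where $\mf r_m$ is a sum of irreducible representations of the triple of dimension $m+1$. Each $\mf r_m$ is $L$-invariant, $\mf r=0$ only if $G=\PSL(2,\R)$, and
\[h=1+\tfrac12\textstyle\sum_mm\dim\mf r_m.\]
Let $|\cdot|$ be the Euclidean norm on $\mf g$ given by a Cartan involution taking $E$ to $-V$. Let $\|g\|=\|g^{-1}\|$ be the operator norm of $\Ad g$.

Give \emph{depth} $-1$ to $E$, depth $0$ to $A$ and $\mf z$, depth $1$ to $V$, and depth $i$ to the vectors of weight $m-2i$ in $\mf r_m$. The vectors of depth at most $i$ span $\{Y:\ad_E^{i+1}Y\in\R E\}$. By the Leibniz rule, these spaces form a Lie algebra filtration. For $R\ge1$ put $\|Y\|_R^2=\sum_iR^{2i}|Y_i|^2$, where $Y_i$ is the component of depth $i$. Then, uniformly in $R$,
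\begin{equation}\label{eq:norm}
\|[Y,Y']\|_R\lesssim\|Y\|_R\|Y'\|_R,\qquad \|\Ad(a_R)Y\|_R^2=|Y_{\mf l}|^2+\textstyle\sum_mR^m|Y_{\mf r_m}|^2.
\end{equation}
Let $d_R$ be the right invariant Riemannian metric on $G$ defined by $\|\cdot\|_R$. Its small balls are the Kakutani--Bowen balls. By \eqref{eq:norm} and the Campbell--Hausdorff formula, $\exp$ is bi-Lipschitz from $\|\cdot\|_R$ to $d_R$ on a small ball, with radius and constants independent of $R$. The same holds for coordinates of the second kind adapted to $\R E\oplus\mf z\oplus\R A\oplus\R V\oplus\mf r$, or to a coarser splitting. We also have
\begin{equation}\label{eq:len}
d_R(\exp Y,e)\le|Y|\ \ (Y\in\operatorname{Lie}N),\qquad d_R(v_r,e)\lesssim R|r|,\qquad d_R(u_t,e)\lesssim\log(2+|t|/R).
\end{equation}
The last bound follows from $u_t=a_qu_{t/q}a_q^{-1}$.

\subsection{Tracking times}
Let $B_\ve=\{g:\|\Ad g-1\|<\ve\}$. For $g\in G$ define
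\[I_\ve(g)=\{t:gu_{-t}\in UB_\ve\},\qquad \cT_\ve(g)=\operatorname{dist}(0,\R\setminus I_\ve(g)).\]
Thus the orbits of $x$ and $gx$ stay close, after reparametrization, for time $\cT_\ve(g)$. The sets $I_\ve(g)$ form a semialgebraic family, so their number of components is uniformly bounded.

\begin{lemma}\label{lem:track}
There is $\ve_1>0$ such that the following hold for $\ve'\le\ve\le\ve_1$, $R\ge1$ and $g\in B_\ve$.
\begin{enumerate}[(1)]
\item If $\cT_\ve(g)\ge R$, then $d_R(g,e)\le C\ve\le1$. Moreover, there is $\tau:[-R,R]\to\R$ with $\tau(0)=0$, $|\tau'-1|\le\frac1{100}$ and $u_{\tau(t)}gu_{-t}\in B_{C\ve}$.
\item If $d_R(g,e)\le\ve$, then $\cT_{C\ve}(g)\ge R$.
\item If $\cT_\ve(g)\ge R$ and $|I_{\ve'}(g)\cap[-R,R]|\ge R$, then $\cT_{C\ve'}(g)\ge2R$.
\item If $\cT_\ve(g)=\infty$, then $g\in N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g=u_bza_qv_r\exp w$ with $z\in\exp\mf z$ and $w\in\mf r$. Then $(z,q,r,w)$ are local coordinates on $U\backslash G$. By \eqref{eq:sl2},
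\begin{equation}\label{eq:hol}
u_{\tau(t)}gu_{-t}=u_b\,z\,a_{q/(1-rt)^2}\,v_{r/(1-rt)}\exp(\Ad(u_t)w),\qquad\tau(t)=\frac{qt}{1-rt}.
\end{equation}
By continuity, the coordinates on the right stay $C\ve$-close to those of $e$ on the component of $0$ in $I_\ve(g)$. If $\cT_\ve(g)\geq R$, this gives $|r|\lesssim\ve/R$ and $\sup_{|t|\le R}|\Ad(u_t)w|\lesssim\ve$. The supremum is comparable to $\|w\|_R$, as in \cite[Section 3.1]{KKVW1}. This proves (1) and (4), and reading \eqref{eq:hol} in the other direction proves (2). In (3), $z$ is $C\ve'$-close to $e$, and the polynomials $1-rt-q^{1/2}$ and $\Ad(u_t)w$ are $O(\ve')$ on half of $[-R,R]$. By the Remez inequality they are $O(\ve')$ on $[-2R,2R]$.
\end{proof}

\subsection{Cusps and matrix coefficients}
By \cite{KM2}, all points of $X$ outside a set of measure $O(P^{-c})$ have the form $g\Gamma$ with $\|g\|\le P$. At such points the injectivity radius is $\gtrsim P^{-2}$.

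\begin{lemma}\label{lem:mix}
There is $\zeta\in(0,1]$ such that for all $\phi\in L^2(X)$ of mean zero,
\[|\langle\phi\circ u_t,\phi\rangle|\lesssim(1+|t|)^{-\zeta}\log(2+|t|)\,\big(\|\phi\|_2+\|(E-V)\phi\|_2\big)^2.\]
If $G$ has real rank at least two, one can take $\zeta=1$.
\end{lemma}

\begin{proof}
Let $H$ be the subgroup generated by the triple. Consider vectors of mean zero that are finite under the maximal compact subgroup of $G$. In real rank at least two, Oh's theorem \cite[Theorem 1.1]{Oh} bounds their matrix coefficients at a point $a$ of the closed positive chamber by a constant times $\Xi(\operatorname{diag}(\beta(a),1))$. Here $\beta$ is the highest restricted root and $\Xi$ is the Harish-Chandra function of $\operatorname{PGL}(2,\R)$. Choose the chamber to contain $A$. Then $\beta(a_q)\ge q$ for $q\ge1$, so the coefficients are $O(q^{-1/2}\log 2q)$ at $a_q$. Hence they lie in $L^{2+\ve}(H)$ for every $\ve>0$.

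By \cite[Theorems 1 and 2]{CHH}, the restriction to $H$ is tempered, and the matrix coefficients of unit eigenvectors of $E-V$ are bounded by $\Xi$. Since $\Xi(u_t)\lesssim\log(2+|t|)/(1+|t|)$, expanding $\phi$ in eigenvectors gives the claim with $\zeta=1$. For general $G$, the spectral gap gives decay $O(q^{-c})$ \cite[Section 3]{KM2}, and \cite{CHH} gives the same bound with $\Xi^{1/k}$ for some integer $k$.
\end{proof}

\section{Return times to Kakutani--Bowen balls}\label{sec:NR}

\begin{definition}
A unipotent flow is \emph{$\theta$-nonrecurrent} if there is $\kappa_1>0$ such that for almost every $x$ and all $R\ge R_0(x)$,
\begin{equation}\label{eq:NR}
\gamma\in\Gamma_x,\quad|b|\le R^\theta,\quad d_R(\gamma,u_b)\le\kappa_1\log R\qquad\Longrightarrow\qquad\gamma=e.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:NR}
If $G\ne\PSL(2,\R)$, the flow is $\theta$-nonrecurrent for some $\theta>1$. If moreover $\zeta=1$, it is $\theta$-nonrecurrent for every $\theta<h$.
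\end{proposition}

\subsection{Thin neighborhoods of $L$}
For $\lambda\ge2$ and $\eta>0$ put
\[\cN(\eta)=\{\exp w:w\in\mf r,\ |w_{\mf r_m}|\le\eta^m\text{ for all }m\},\qquad \cS(\lambda,\eta)=\{\ell\in L:\|\ell\|\le\lambda\}\,\cN(\lambda\eta).\]
In this section $G\neq\PSL(2,\R)$, and $\lambda$ is always at most a small power of $1/\eta$. By Section \ref{sec:metrics} with $R=(C\eta)^{-2}$, we have $\cN(\eta)\cN(\eta)\subset\cS(2,C\eta)$. Also $\ell\cN(\eta)\ell^{-1}\subset\cN(\|\ell\|\eta)$ for $\ell\in L$. Hence
\begin{equation}\label{eq:S}
\begin{gathered}
\cS(\lambda,\eta)\cS(\lambda',\eta)\subset\cS(C\lambda\lambda',\eta),\qquad\cS(\lambda,\eta)^{-1}\subset\cS(\lambda^2,\eta),\\
\eta^{2(h-1)}\lesssim\vol\cS(\lambda,\eta)\lesssim\lambda^C\eta^{2(h-1)}.
\end{gathered}
\end{equation}

The first lemma is similar to the exceptional set estimates of \cite{LW}.

\begin{lemma}\label{lem:short}
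$\mu\{x:\Gamma_x\cap\cS(\lambda,\eta)\ne\{e\}\}\lesssim\lambda^C\eta^c$.
\end{lemma}

\begin{proof}
For $\gamma,g\in G$, let $F_\gamma(g)$ be the squared Hilbert--Schmidt norm of the block $\mf l\to\mf r$ of $\Ad(g\gamma g^{-1})$. If $g\gamma g^{-1}\in\cS(\lambda,\eta)$, then $F_\gamma(g)\lesssim\lambda^4\eta^2$. Fix a small ball $B=B_\ve$. If $F_\gamma$ vanishes on $B$, then all conjugates of $\gamma$ normalize $\mf l$. This forces $\gamma=e$, because $G$ is simple and $\mf l$ is not an ideal. The semialgebraic \L ojasiewicz inequality \cite[Section 2.6]{BCR} therefore gives
\[\sup_BF_\gamma\gtrsim\|\gamma\|^{-C}\|\Ad\gamma-1\|^C.\]
The $F_\gamma$ lie in a finite dimensional space of analytic functions. So $\vol\{g\in B:F_\gamma(g)\le\delta\sup_BF_\gamma\}\lesssim\delta^c$, by \cite[Proposition 3.4]{KM1}.

Cover $\{\|g\|\le P\}$ by $O(P^C)$ sets $Bg_0$. For each $g_0$ we need only consider $\gamma\in g_0\Gamma g_0^{-1}\setminus\{e\}$ with $\|\gamma\|\lesssim\lambda$. There are $O((\lambda P)^C)$ of these, and they satisfy $\|\Ad\gamma-1\|\gtrsim P^{-2}$. The measure in question is thus $\lesssim P^{-c}+(\lambda P)^C\eta^c$. Take $P$ to be a small power of $1/\eta$.
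\end{proof}

\begin{lemma}\label{lem:count}
Suppose $\zeta=1$ and $2\le M\le\eta^{-2(h-1)}$. Let $n(x)$ be the number of elements of $\Gamma_x$ in $\cS(\lambda,\eta)u_{[-M,M]}$. There is a set $Y$ with $\mu(X\setminus Y)\lesssim\lambda^C\eta^c$ and $\int_Yn\,d\mu\lesssim\lambda^C\log^2M$.
\end{lemma}

\begin{proof}
Let $S_0=\cS(2,\eta)$, and choose $S=\cS(\lambda^C,\eta)$ containing $u_{[-1,1]}\cS(\lambda,\eta)^{-1}S_0$. Let $Y_0$ be the set of $x$ for which $g\mapsto gx$ is injective on $S$, and put $Y=\{y:S_0^{-1}y\subset Y_0\}$. The bound on $\mu(X\setminus Y)$ follows from \eqref{eq:S} and Lemma \ref{lem:short}.

For $x\in Y_0$ let $\phi$ be the indicator function of $Sx$. It is invariant under $\exp\R(E-V)$. Let $g\in S_0$. If $\gamma=su_b$ is counted by $n(gx)$ and $|t-b|\le1$, then $u_t\gamma^{-1}g\in S$, and so $u_tgx\in Sx$. By injectivity, different $\gamma$ give disjoint intervals of $t$. Therefore, by Lemma \ref{lem:mix},
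\[\int_{S_0}n(gx)\,dg\le\int_{|t|\le M+1}\langle\phi\circ u_t,\phi\rangle\,dt\lesssim M(\vol S)^2+\vol S\cdot\log^2M.\]
The integral of the left side over $x\in Y_0$ is at least $\vol S_0\int_Yn\,d\mu$. Now apply \eqref{eq:S}.
\end{proof}

This bound does not tend to zero. We will apply it at a coarser resolution $\eta'$, and use the next lemma to pass to the resolution $\eta$. Let $m$ be the least index with $\mf r_m\ne0$, and let $Z\in\mf r_m$ be a unit vector of weight $m$. The group $z_t=\exp(tZ)$ commutes with $U$. For $0<\sigma\le\frac12$ and $B\ge1$, put
\[\eta'=\eta^{1-\sigma},\qquad\cG=\{z_tv_r:|t|\le\eta'^m,\ |r|\le1/(10B)\},\]
and give $\cG$ the normalized measure $dt\,dr$.

\begin{lemma}\label{lem:gain}
For $\gamma\in G$, let $\cG_\gamma$ be the set of $g\in\cG$ such that $g\gamma g^{-1}\in\cS(\lambda,\eta)u_b$ for some $b$ with $B\le|b|\le2B$. Then $\cG_\gamma$ has measure $\lesssim\lambda^C(\eta^{m\sigma/2}+1/B)$. It is empty unless $\gamma\in\cS(\lambda^C,\eta')u_{[-3B,3B]}$.
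\end{lemma}

\begin{proof}
Put $\gamma_r=v_r\gamma v_{-r}$, and suppose $z_t\gamma_rz_{-t}=su_b$ with $s\in\cS(\lambda,\eta)$ and $B\le|b|\le2B$. Then $\gamma=v_{-r}z_{-t}sz_t\cdot u_bv_r$, so the last assertion follows from \eqref{eq:sl2} and \eqref{eq:S}. Put $\Delta(r)=|\Ad(\gamma_r)Z-Z|$ and $\delta=\eta^{m\sigma/2}$.

Suppose first that $\Delta(r)\ge\delta$. Since $z_t$ and $u_b$ fix $Z$, the vector $W=\Ad(s^{-1})Z-Z$ has norm $\gtrsim\delta/\lambda$. It lies within $O(\lambda^C\eta^m)$ of $\mf r$. If $z_{t+\tau}v_r$ also belongs to $\cG_\gamma$, with data $s',b'$, then
\[s^{-1}s'u_{b'-b}=s^{-1}z_\tau sz_{-\tau}=\exp\big(\tau W+O(\lambda^2\tau^2)\big).\]
The right side is close to $e$. So $\|u_{b'-b}\|\lesssim\lambda^2$, and the left side lies in $\cS(\lambda^C,\eta)$. Hence the $\mf r$-component of its logarithm is $O(\lambda^C\eta^m)$. As $\tau^2\lesssim\eta^m$, we get $|\tau|\lesssim\lambda^C\eta^m/\delta=\lambda^C\delta\eta'^m$. So for this $r$, only a proportion $O(\lambda^C\delta)$ of the values of $t$ occur in $\cG_\gamma$.

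Suppose now that $\Delta(r)<\delta$, and that also $\Delta(r+\rho)<\delta$ with $|\rho|\le1/(5B)$. Applying \eqref{eq:sl2} to $\gamma_{r+\rho}=v_\rho z_{-t}sz_t\cdot u_bv_{-\rho}$ gives
\[\Ad(\gamma_{r+\rho})Z=(1-\rho b)^m\Ad(\gamma_r)Z+O(\lambda/B).\]
Hence $|\rho|B\lesssim\delta+\lambda/B$. So the values of $r$ of this second kind that occur in $\cG_\gamma$ have proportion $O(\delta+\lambda/B)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:NR}}
Let $R$ be a large power of $2$, and put $\eta=R^{-1/2}$, $M=2^\theta R^{\theta-1}$ and $\lambda=R^{C\kappa_1}$. By \eqref{eq:norm}, conjugation by $a_R^{-1}$ takes a small $d_R$-ball into $\cS(2,\eta)$. By \eqref{eq:S}, it takes a ball of radius $O(\kappa_1\log R)$ into $\cS(\lambda,\eta)$. So if \eqref{eq:NR} fails for $x$ at a scale in $[R,2R]$, the stabilizer of $a_R^{-1}x$ contains a nontrivial element of $\cS(\lambda,\eta)u_b$ with $|b|\le M$. By the Borel--Cantelli lemma, it suffices to show that this event has probability $O(R^{-c})$ when $\kappa_1$ is small.

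For a small constant $c_0$, the range $|b|\le R^{c_0}$ is handled by Lemma \ref{lem:short}, with $C\lambda\|u_{R^{c_0}}\|$ in place of $\lambda$. This proves the first assertion.

For the second, choose $\sigma$ with $\theta-1<(1-\sigma)(h-1)$. Then Lemma \ref{lem:count} applies to $(\lambda^C,\eta',3M)$. Let $R^{c_0}\le B\le M$, and let $\mathcal B$ be the set of points whose stabilizer meets $\cS(\lambda,\eta)u_b$ for some $B\le|b|\le2B$. By the invariance of $\mu$ and Lemma \ref{lem:gain},
\[\mu(\mathcal B)=\int_X\int_{\cG}1_{\mathcal B}(gx)\,dg\,d\mu\lesssim\mu(X\setminus Y)+\lambda^C(\eta^{m\sigma/2}+R^{-c_0})\int_Yn\,d\mu.\]
This is $O(R^{-c})$ if $\kappa_1$ is small in terms of $\sigma$ and $c_0$. Summing over $O(\log R)$ values of $B$ finishes the proof.\qed

\section{Transverse regularity of orbit equivalences}\label{sec:holder}

In this section $\psi:X_1\to X_2$ is an orbit equivalence of unipotent flows, $\dis(\psi)<\theta<\theta'$, and $X_1$ is $\theta'$-nonrecurrent. We allow $G_2=\PSL(2,\R)$.

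Choose a compact set $K_0$ in the domain of $\psi$ on which $\psi$ is continuous, \eqref{eq:dis} holds, and $J$, $1/J$ and $R_0$ are bounded. Write $\omega=\omega_{K_0}$ and $\bo=\bo_{K_0}$. Let $K_1$ be the set of $x\in K_0$ such that $K_0$ has density at least $0.99$ in every orbit segment centered at $x$. Let $K$ be the set of $x\in K_1$ such that $\psi(K_1)$ has density at least $0.99$ in every orbit segment centered at $\psi(x)$. By Lusin's theorem and the maximal inequality, $\mu_1(K)$ can be made arbitrarily close to $1$.

\begin{proposition}\label{prop:holder}
For every sufficiently small $\ve>0$ there is $\hat\ve>0$ with the following property. Let $\rho\ge1$, $g\in B_{\hat\ve}$ and $x,gx\in K$. If $\cT_{\hat\ve}(g)\ge2\bo(2\rho)$, then $\psi(gx)=g'\psi(x)$ with $g'\in B_\ve$ and $\cT_\ve(g')\ge\rho$.
\end{proposition}

\begin{proof}
Fix $\kappa>0$ much smaller than $\kappa_1$, with $\theta(1+\kappa)<\theta'$, and then a large power $r_0$ of $2$. Choose $\ve_2<\ve_1$, below the injectivity radius on $K_0$, with $\cT_{\ve_1}\ge r_0$ on $B_{\ve_2}$. Let $\ve$ be so small that points of $\psi(K_0)$ related by $B_{C\ve}$ have preimages related by $B_{\ve_2}$. Points of $\psi(K_0)$ have free orbits. So by compactness we may also assume that their stabilizers meet $u_{[-\omega(1),\omega(1)]}\overline{B_{C\ve}}$ only in $e$.

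Put $\ve'=\ve/C$. If $\hat\ve$ is small, then for $x_1,y_1\in K_0$,
\begin{equation}\label{eq:lusin}
y_1\in u_{[-1,1]}B_{C\hat\ve}\,x_1,\quad\psi(y_1)=k\psi(x_1),\quad k\in B_{C\ve}\qquad\Longrightarrow\qquad k\in UB_{\ve'}.
\end{equation}
Indeed, a limit of counterexamples would have $k\notin U$ and $k\psi(x_1)=u_s\psi(x_1)$ with $|s|\le\omega(1)$, which we have excluded.

Let $y=gx$. By uniform continuity, $\psi(y)=g'\psi(x)$ with $g'\in B_\ve$, and $\cT_\ve(g')$ is as large as we wish when $\hat\ve$ is small. Suppose that $\cT_\ve(g')<\rho$. Decreasing $\rho$, we may assume instead that $\cT_\ve(g')=\rho$. Put $D=\bo(2\rho)$. Let $\tau$ and $\sigma$ be the reparametrizations given by Lemma \ref{lem:track}(1) for $g$ and $g'$, and put $g(t)=u_{\tau(t)}gu_{-t}$. By the definition of $K$, the set
\[\cE=\{s\in[-\rho,\rho]:u_s\psi(x)\in\psi(K_1),\ u_{\sigma(s)}\psi(y)\in\psi(K_1)\}\]
has measure at least $1.9\rho$. For $s\in\cE$, write the preimages of these two points as $x_s=u_tx$ and $y_s=u_{\tilde t}y$. Here $t=t(s)$ and $\tilde t=\tilde t(s)$ satisfy $|t|,|\tilde t|\le D$. Then $y_s=g_sx_s$ with $g_s\in B_{\ve_2}$. Put
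\[\hat g_s=u_{-\tilde t}\,g_su_t,\qquad r(s)=\cT_{\ve_1}(g_s)=\operatorname{dist}\big(t,\R\setminus I_{\ve_1}(\hat g_s)\big)\ge r_0.\]
Note that $y=\hat g_sx$. We will show that $\hat g_s=g$ for most $s$. For each power $r\geq r_0$ of $2$, let
\[\cE_r=\{s\in\cE:\hat g_s\ne g,\ r\le r(s)<2r\}.\]

\emph{Step 1. If $\hat g_s\ne g$ and $r_0\le r\le r(s)$, then $\omega(r^{1+\kappa})\le2\rho$.} The element
\[u_{\tilde t}\,\hat g_sg^{-1}u_{-\tilde t}=g_s\,g(t)^{-1}u_{\tau(t)-\tilde t}\]
is nontrivial and fixes $y_s$. By Lemma \ref{lem:track}(1), it lies within distance $2$ of $u_{\tau(t)-\tilde t}$ for the metric $d_{\min(r,D)}$. So \eqref{eq:NR} gives $\min(r,D)^{\theta'}<3D$. As $D$ is large, this means $r^{\theta'}<3D$. If $\omega(r^{1+\kappa})>2\rho$, then $D\le\bo(\omega(r^{1+\kappa}))\lesssim r^{\theta(1+\kappa)}$, a contradiction. In particular, $r(s)$ is finite.

\emph{Step 2. If $s,s'\in\cE_r$ and $|t-t'|\le r^{1+\kappa}$, then $\hat g_s=\hat g_{s'}$.} Here $t'=t(s')$ and $\tilde t'=\tilde t(s')$. We have $|\sigma(s)-\sigma(s')|\le2|s-s'|\le2\omega(r^{1+\kappa})$. Hence $|\tilde t-\tilde t'|\le r^{\theta'}$, by \eqref{eq:dis}. The element
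\[u_{\tilde t}\,\hat g_s\hat g_{s'}^{-1}u_{-\tilde t}=g_su_{t-t'}g_{s'}^{-1}u_{\tilde t'-\tilde t}\]
fixes $y_s$. By \eqref{eq:len}, its $d_r$-distance from $u_{\tilde t'-\tilde t}$ is $O(1+\kappa\log r)$. So it is trivial by \eqref{eq:NR}.

\emph{Step 3. $|\cE_r|\lesssim\rho r^{-\kappa}$, with a constant depending only on $K_0$.} Choose a maximal family of points $s_i\in\cE_r$ for which the times $t(s_i)$ are $r^{1+\kappa}$-separated. The intervals of length $r^{1+\kappa}$ centered at these times are disjoint. On each of them the orbit of $x$ spends most of its time in $K_0$, because $x_{s_i}\in K_1$. By Step 1, $\alpha(\cdot,x)$ maps all those times into $[-3\rho,3\rho]$. Since $1/J$ is bounded on $K_0$, there are $O(\rho/r^{1+\kappa})$ points $s_i$.

By Step 2, every point of $t(\cE_r)$ lies within $2r$ of the boundary of some $I_{\ve_1}(\hat g_{s_i})$. Each of these sets has boundedly many components. So $|t(\cE_r)|\lesssim\rho r^{-\kappa}$, and the claim follows because $J$ is bounded on $K_0$.

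\smallskip
Summing over $r\ge r_0$, we find that $\hat g_s=g$ on a set of measure at least $\rho$. For such $s$ we have $g_s=u_{\tilde t-\tau(t)}g(t)$. Here $|\tilde t-\tau(t)|\le1$, since $g_s$ and $g(t)$ are both close to $e$. By \eqref{eq:lusin}, $s\in I_{\ve'}(g')$. Lemma \ref{lem:track}(3) now gives $\cT_\ve(g')\ge2\rho$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:N}
There is a continuous homomorphism $\Theta:N_1\to N_2/U_2$ with kernel $U_1$ such that, for each $n\in N_1$, we have $\psi(nx)\in\Theta(n)\psi(x)$ almost everywhere.
\end{lemma}

\begin{proof}
Since $G_i$ is simple, almost no conjugate of a nontrivial element lies in a given proper algebraic subgroup. So $\Gamma_x\cap N_i=\{e\}$ for almost every $x\in X_i$.

If $n\in N_1\cap B_{\hat\ve}$, then $\cT_{\hat\ve}(n)=\infty$. By Proposition \ref{prop:holder} and Lemma \ref{lem:track}(4), $\psi(nx)=g'\psi(x)$ with $g'\in N_2\cap B_\ve$ for $x\in K\cap n^{-1}K$. The condition $\psi(nx)\in N_2\psi(x)$ depends only on the orbit of $x$, and so does the resulting class in $N_2/U_2$. By ergodicity, the condition holds almost everywhere and the class is a constant $\Theta(n)$. The elements $n$ with this property form a group, which must be $N_1$. The map $\Theta$ is a homomorphism, and it is continuous because $\ve$ is arbitrary. If $\Theta(n)$ is trivial, then $nx\in U_1x$ almost everywhere, so $n\in U_1$.
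\end{proof}

\section{Rigidity below the threshold}\label{sec:rigid}

\begin{proposition}\label{prop:rigid}
If both flows are $\theta'$-nonrecurrent and $\dis(\psi)<\theta'$, then $\psi$ is algebraic.
\end{proposition}

We keep the notation of Section \ref{sec:holder}, and arrange that $R_0$ is also bounded on $\psi(K_0)$. After shrinking $K$ slightly, Proposition \ref{prop:holder} also holds for $\psi^{-1}$ on $\psi(K)$, with $\omega$ in place of $\bo$.

\subsection{Renormalization}
Lift $q\mapsto\Theta(a_q)$ to a one-parameter subgroup $a'_q$ of $N_2$. The map $a_q'^{-1}\psi a_q\psi^{-1}$ takes almost every orbit to itself. So Lemma \ref{lem:mod} gives $a'_qu_ta_q'^{-1}=u_{qt}$. Put $a=a_2\in G_1$ and $a'=a'_2\in G_2$. For $n\in\Z$ define $f_n$ by
\[\psi(a^nx)=a'^nu_{f_n(x)}\psi(x).\]
Then
\begin{equation}\label{eq:f}
f_{n+m}(x)=f_n(x)+2^{-n}f_m(a^nx).
\end{equation}
A priori $f_1$ is only measurable. The next lemma is our substitute for integrability.

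\begin{lemma}\label{lem:exp}
There is $C_1$ such that $\sum_{n\geq1}\mu_1\{x\in K\cap a^nK:|f_{-n}(x)|>2^{C_1n}\}<\infty$.
\end{lemma}

\begin{proof}
Fix a small $\kappa>0$, then a large $C_1$, and let $n$ be large. For $F\ge2^{C_1n}$ put
\[P=\{x\in K\cap a^nK:F<f_{-n}(x)\le2F\}.\]
We claim that there are no $x_1,x_2\in P$ with $\psi(x_2)=v_r\psi(x_1)$ and $F^{\kappa-1}\le r\le F^{2\kappa-1}$. Granting this, the sets $v_{jF^{\kappa-1}}\psi(P)$, $0\le j\le F^\kappa$, are disjoint, so $\mu_2(\psi(P))\le F^{-\kappa}$. By Lemma \ref{lem:mod} and the bounds on $J$, we get $\mu_1(P)\lesssim F^{-\kappa}$. Negative values of $f_{-n}$ are treated in the same way, with $r<0$. Summing over dyadic $F$ and over $n$ proves the lemma.

Suppose that such $x_1,x_2$ exist. Fix $\ve,\hat\ve$ as in Proposition \ref{prop:holder} for $\psi$. Apply that proposition to $\psi^{-1}$ with $\hat\ve/C$ in place of $\ve$, and call the resulting constant $\check\ve$. Put
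\[\rho=F^{(1-3\kappa)/\theta},\qquad R=2^{n+1}\bo(2\rho).\]
Since $C_1$ is large, $2^{n+2}\le\rho^{\kappa_0}$, and \eqref{eq:dis} gives $\omega(2R)\lesssim F^{1-3\kappa}$. On the other hand, $\cT_{\check\ve}(v_r)\gtrsim F^{1-2\kappa}$. Therefore $x_2=gx_1$, with $g\in B_{\hat\ve/C}$ and $\cT_{\hat\ve/C}(g)\ge R$.

By \eqref{eq:norm}, $\|\Ad(a^{-n})Y\|_{2^{-n}R}\le\|Y\|_R$. Also, $\Ad(a^{-n})$ contracts the $E$-component. So Lemma \ref{lem:track} shows that $a^{-n}ga^n\in B_{\hat\ve}$ and $\cT_{\hat\ve}(a^{-n}ga^n)\ge2\bo(2\rho)$. By Proposition \ref{prop:holder}, the points $w_i=\psi(a^{-n}x_i)$ satisfy $w_2=g'w_1$, with $g'\in B_\ve$ and $d_\rho(g',e)\le1$.

We now compute their relative position in a second way. With $c_i=f_{-n}(x_i)$, formula \eqref{eq:sl2} in $G_2$ gives
\[w_2=a'^{-n}u_{c_2}v_ru_{-c_1}a'^nw_1=k\,u_b\,w_1,\qquad k=a'^{-n}v_{r'}a_q\,a'^n,\]
where $|b|\le2F$, $0<r'\le1/F$, and $q=(1+rc_2)^2\in[F^{2\kappa},9F^{4\kappa}]$. By \eqref{eq:len}, $d_\rho(k,e)\lesssim n+\kappa\log F$. Our choice of $\kappa$ and $C_1$ ensures that $d_\rho(g'^{-1}k,e)\le\kappa_1\log\rho$ and $2F\le\rho^{\theta'}$. Hence \eqref{eq:NR} at $w_1$ gives $g'=ku_b$.

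It follows that $\Ad(a'^ng'a'^{-n})E=q\Ad(v_{r'})E$. So $F^{2\kappa}\le q\lesssim\|a'\|^{2n}$, which is false if $C_1$ is large.
\end{proof}

\begin{lemma}\label{lem:phi}
There is a measurable function $f$ such that $\varphi(x)=u_{f(x)}\psi(x)$ satisfies $\varphi(a_qx)=a'_q\varphi(x)$ almost everywhere, for each $q$.
\end{lemma}

\begin{proof}
By \eqref{eq:f}, $f_{-n}(a^nx)=-2^nf_n(x)$. So Lemma \ref{lem:exp} and the Borel--Cantelli lemma give a set $K'\subset K$ of positive measure with $|f_n(x)|\lesssim2^{C_1n}$ whenever $n\geq1$ and $x,a^nx\in K'$. Since $a$ is ergodic, the visit times $n_k$ of almost every $x$ to $K'$ satisfy $n_{k+1}-n_k=o(n_k)$. By \eqref{eq:f}, $f_{n_k}(x)$ converges. Its limit satisfies $f(x)=f_1(x)+\frac12f(ax)$, which says that $\varphi(ax)=a'\varphi(x)$.

For general $q$, write $\varphi(a_qx)=a'_qu_{b(x)}\varphi(x)$. Since $a$ commutes with $a_q$, we have $b(ax)=2b(x)$. So $b=0$ by recurrence.
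\end{proof}

Write $\mf g_2=\mf n^+\oplus\mf m\oplus\mf n^-$, according to whether the eigenvalues of $\Ad a'$ have modulus greater than, equal to, or less than $1$. Then $E\in\mf n^+$ and $a'_q\in\exp\mf m$. Put $N^-=\exp\mf n^-$. By the Jordan form, $g\in N^-$ as soon as $a'^nga'^{-n}\to e$ along a subsequence.

\begin{lemma}\label{lem:stable}
For each $r$ and almost every $x$, we have $\varphi(v_rx)=\xi(r,x)\varphi(x)$ with $\xi(r,x)\in N^-$.
\end{lemma}

\begin{proof}
Let $K^*\subset K$ be a compact set of measure greater than $\frac12$ on which $f$ is continuous. Put $y=v_rx$, and call $n$ \emph{good} if $a^nx,a^ny\in K^*$. By the ergodic theorem at $x$ and at $y$, consecutive good times $n<n'$ satisfy $n'-n=o(n)$.

We have $a^ny=v_{2^{-n}r}a^nx$, and $\bo(\rho)=O(\rho^\theta)$. So for large good $n$, Proposition \ref{prop:holder} gives $\varphi(a^ny)=k_n\varphi(a^nx)$, where $d_\rho(k_n,e)\lesssim1$ for all $1\le\rho\le2^{cn}$. By continuity on $K^*$, $k_n\to e$. The element $k_n^{-1}a'^{\,n-n'}k_{n'}a'^{\,n'-n}$ fixes $\varphi(a^nx)$, and its $d_{2^{cn}}$-distance from $e$ is $o(n)$. Conjugate it by the bounded element $u_{-f(a^nx)}$ and apply \eqref{eq:NR} with $b=0$. This shows that it is trivial for large $n$. Thus $\xi=a'^{-n}k_na'^n$ does not depend on the large good time $n$. It satisfies $\varphi(y)=\xi\varphi(x)$ and lies in $N^-$.
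\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid} and of Theorem \ref{thm:main}(1)}
Define $\tilde\alpha$ by $\varphi(u_tx)=u_{\tilde\alpha(t,x)}\varphi(x)$. Lemma \ref{lem:phi} gives
\begin{equation}\label{eq:scale}
\tilde\alpha(t,a^nx)=2^n\tilde\alpha(2^{-n}t,x).
\end{equation}
A stabilizer that meets $N^-$ nontrivially forces the forward $a'$-orbit to diverge. By recurrence, this happens at $\varphi(x)$ only for a null set of $x$. So $\xi(r,x)$ is unique, and $\xi$ is a measurable cocycle. Like every measurable cocycle over a flow, $\xi(r,\cdot)$ and $\tilde\alpha(t,\cdot)$ tend to the identity in measure as $r,t\to0$.

Write \eqref{eq:sl2} as $u_sv_r=v_{r'}a_qu_t$, where $s=t/(1-rt)$ and $q=(1-rt)^{-2}$. Applying both sides to $x$, and then applying $\varphi$, gives
\[u_{\tilde\alpha(s,v_rx)}\,\xi(r,x)\,\varphi(x)=\xi(r',a_qu_tx)\,a'_q\,u_{\tilde\alpha(t,x)}\,\varphi(x).\]
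Fix a small $r>0$. For a positive measure set of $(t,x)$, all the factors are much closer to $e$ than the injectivity radius at $\varphi(x)$. There the identity holds in $G_2$:
\begin{equation}\label{eq:flat}
\xi(r,x)\,u_{-\tilde\alpha(t,x)}=u_{-\tilde\alpha(s,v_rx)}\,\xi(r',a_qu_tx)\,a'_q.
\end{equation}
Each $g$ near $e$ factors analytically as $g^+g^0g^-$ along $\mf n^+\oplus\mf m\oplus\mf n^-$. The middle factor of the right side of \eqref{eq:flat} is $a'_q$. Choose a linear functional $\chi$ on $\mf m$ with $\chi(\log a'_q)=\log q$. Put $F_x(b)=\chi\big(\log(\xi(r,x)u_{-b})^0\big)$, which is analytic for $b$ near $0$. Then
\[F_x(\tilde\alpha(t,x))=-2\log(1-rt)\]
on a positive measure set of $(t,x)$. The right side is injective in $t$. So for a positive measure set of $x$, the function $F_x$ is not constant, and $\tilde\alpha(\cdot,x)$ agrees with an analytic function on a set of positive measure.

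Passing to density points and using the cocycle identity, we obtain a positive measure set of $x$ for which $2^n\tilde\alpha(2^{-n}t,x)\to\lambda(x)t$, locally in measure in $t$. By \eqref{eq:scale}, this set and the function $\lambda$ are $a$-invariant. So the set is conull and $\lambda$ is constant. But all the functions $\tilde\alpha(t,a^nx)-\lambda t$ have the same distribution. Hence $\tilde\alpha(t,x)=\lambda t$.

If $\lambda=0$, then $\varphi$ is constant, and $\psi$ takes values in one orbit, which is impossible. So $\varphi$ is injective on orbits, and it sends distinct orbits to distinct orbits. The measure $\varphi_*\mu_1$ is invariant under the flow and is carried by $\mu_2$-generic points, so it equals $\mu_2$. Thus $\varphi$ is an isomorphism between the unipotent flows $u_t$ and $u_{\lambda t}$. Such an isomorphism is affine by the theorem of Ratner and Witte \cite[Corollary 6]{R4}, \cite{W}. This proves Proposition \ref{prop:rigid}.

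Theorem \ref{thm:main}(1) now follows from Proposition \ref{prop:NR} and Lemma \ref{lem:mix}.\qed

\section{Flexibility above the threshold}\label{sec:flex}

\begin{proposition}\label{prop:flex}
Suppose that $\theta>1+(h_i-1)/\zeta_i$ for $i=1,2$. Then there is a measure preserving $L^{1/\theta}$ orbit equivalence $\psi:X_1\to X_2$ with $\dis(\psi)\le\theta$. The same holds, with no condition for $i=2$, if $X_2$ is the suspension of the dyadic odometer.
\end{proposition}

Fix $\theta_1<\theta$ satisfying the same inequalities, and then a small $\kappa>0$ with $\theta_1(1+\kappa)<\theta$. Choose powers $n_j,D_j$ of $2$, with $n_0$ large, such that
\[D_j\asymp n_j^{\theta_1},\qquad n_{j+1}\asymp D_j^{1+\kappa}.\]
Put $\delta_j=n_j^{-\kappa}$, $R_j=n_j/\delta_j$ and $\epsilon_j=\delta_j^3$. We first work with one flow, and omit the index $j$ when it is fixed.

\subsection{Towers}
Let $\mf q\subset\mf g$ be the span of the vectors of nonnegative depth. Cubes in $\mf q$ are taken in a basis that is orthonormal for $\|\cdot\|_R$. Suppose that $z\in X$ has $d_R$-injectivity radius at least $C\delta^{1/2}$. The \emph{chart} at $z$ consists of the points $u_t\exp(Y)z$ with $|t|\le\delta^{1/2}R$ and $Y$ in the cube of side $\delta^{1/2}$ centered at $0$. Cut it into \emph{boxes}, on each of which $t$ ranges over a half-open interval of length $n$ and $Y$ over a cube of side $\epsilon$. Each box has $d_R$-diameter $O(\delta)$. By \eqref{eq:norm}, its measure is at least $n^{1-h-C\kappa}$.

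\begin{lemma}\label{lem:tower}
For each $j$ there is a finite family of disjoint boxes of total measure $1-O(n_j^{-c})$.
\end{lemma}

\begin{proof}
By \eqref{eq:norm}, the $d_R$-injectivity radius at $x$ is at least the $d_1$-injectivity radius at $a_R^{-1}x$. So charts are defined at all points of a set $X'$ of measure $1-O(\delta^c)$. Take a maximal $c\delta^{1/2}$-separated sequence in $X'$. Its charts cover $X'$ with bounded multiplicity. Keep those boxes of each chart that miss all earlier charts. A point of $X'$ in no kept box lies within $O(\delta)$ of the boundary of a chart. These points have measure $O(\delta^{1/2})$.
\end{proof}

The orbit segments of length $n_j$ that make up these boxes are the \emph{$j$-blocks}. The \emph{type} of a block is its box $Q$, and its \emph{position} is the coordinate $Y$. Let $\nu_j$ be the transverse measure on $j$-blocks, so that $\mu=\nu_j\times dt$ on their union. It is preserved by injective maps along orbits. A $j$-block is \emph{robust} if its position is at distance at least $C\epsilon_{j+1}$ from the boundary of its cube. We divide each $(j+1)$-block into consecutive \emph{windows} of length $D_j$.

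\begin{lemma}\label{lem:transport}
Let $b$ be a robust $j$-block contained in a $(j+1)$-block $B$. For every $B'$ of the same type as $B$, there is a $j$-block $b(B')$ on the orbit of $B'$, of the same type as $b$, with the following properties.
\begin{enumerate}[(1)]
\item Its starting time in $B'$ differs from that of $b$ in $B$ by $O(\delta_{j+1}D_j)$.
\item Its position is a $C$-Lipschitz function of the position of $B'$.
\item Distinct blocks $b$ give distinct blocks $b(B')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d\lesssim\epsilon_{j+1}$ be the distance between the positions of $B$ and $B'$. Their initial points differ by an element $g$ with $d_{R_{j+1}}(g,e)\lesssim d$. Move the first factor on the right of \eqref{eq:hol} to the left. This gives a function $\tau(t)=t+O(dR_{j+1})$ on $[0,n_{j+1}]$, with $\tau'=1+O(d)$, such that $u_{\tau(t)}gu_{-t}$ has no $U$-coordinate. Its other coordinates are $O(d)$ for $\|\cdot\|_{R_{j+1}}$, and hence also for $\|\cdot\|_{R_j}$.

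Let $t$ be the starting time of $b$. Since $b$ is robust, a block of the same type starts on the orbit of $B'$ at time $\tau(t)+O(dR_j)$, and its position is within $O(d)$ of that of $b$. This block is $b(B')$. Now (1) follows from $\epsilon_{j+1}R_{j+1}\lesssim\delta_{j+1}D_j$, and (3) from $dR_j=o(n_j)$. The same computation for two blocks $B'$ and $B''$ gives (2).
\end{proof}

Assign to the $j$-types $Q$ disjoint subsets $\Lambda(Q)$ of $\{1,\dots,D/n\}$, of sizes $\lfloor\mu(Q)D/n\rfloor$. For $y\in X$, let $N_Q(y)$ be the number of robust $j$-blocks of type $Q$ contained in $u_{[\delta D,(1-\delta)D]}\,y$. Put
\[\Delta(y)=1-\frac nD\sum_Q\min\big(|\Lambda(Q)|,N_Q(y)\big).\]

\begin{lemma}\label{lem:equi}
$\int\Delta\,d\mu=O(n^{-c})$.
\end{lemma}

\begin{proof}
Let $Q'\subset Q$ be the union of the robust blocks. Since $\epsilon_{j+1}/\epsilon_j=O(n^{-c})$, we have $\sum\mu(Q')=1-O(n^{-c})$. Let $\phi$ be the indicator function of $a_R^{-1}Q'$. Let $\tilde\phi$ be its convolution with a smooth probability density on $\{\exp s(E-V):|s|\le\delta\epsilon\}$. By \eqref{eq:norm},
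\[\|\phi-\tilde\phi\|_1\lesssim\delta\mu(Q),\qquad\|\tilde\phi\|_2+\|(E-V)\tilde\phi\|_2\lesssim\delta^{-4}\mu(Q)^{1/2}.\]
Put $M=D/R$. Then $M^\zeta\mu(Q)\ge n^{\zeta(\theta_1-1)-(h-1)-C\kappa}$, and $\zeta(\theta_1-1)>h-1$. So for small $\kappa$, Lemma \ref{lem:mix} gives
\[\Big\|\frac1M\int_0^M\tilde\phi\circ u_t\,dt-\mu(Q')\Big\|_2\lesssim M^{-\zeta/2}(\log M)\,\delta^{-4}\mu(Q)^{1/2}\lesssim\delta\mu(Q).\]
Conjugating by $a_R$ and summing over $Q$, we obtain
\[\int\sum_Q\Big|\frac1D\int_0^D1_{Q'}(u_ty)\,dt-\mu(Q')\Big|\,d\mu(y)\lesssim\delta.\]
Passing to the counts $N_Q$ costs $O(\delta+n/D)$ in total. Rounding costs $n/D$ for each of at most $n^{h-1+C\kappa}$ types, and $\theta_1>h$.
\end{proof}

\subsection{Coding by an odometer}
For $0\le t\le sD_j$ we have $\Delta(y)\le\Delta(u_ty)+O(s+n_j/D_j)$. Average over $t$, with $s$ a small negative power of $n_j$. By Lemma \ref{lem:equi}, the mean of $\Delta$ over the initial points of all windows of all $(j+1)$-blocks is $O(n_j^{-c})$.

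In each $(j+1)$-type, choose a block for which this mean is at most the average over the type. In its $k$-th window, give distinct \emph{addresses} $(k,l)$, with $l\in\Lambda(Q)$, to as many of the blocks counted by $N_Q$ as possible. Use Lemma \ref{lem:transport} to carry the addresses to all other blocks of the type. The set $\mathcal A_j=\{1,\dots,n_{j+1}/D_j\}\times\{1,\dots,D_j/n_j\}$ of possible addresses has exactly $n_{j+1}/n_j$ elements. By construction:
\begin{enumerate}[(a)]
\item A $j$-block with address $(k,l)$ lies in the $k$-th window of a $(j+1)$-block, its \emph{parent}. Its type is determined by $l$.
\item The addresses used in a $(j+1)$-block are distinct and depend only on its type. For a given type and address, the position of the $j$-block is a $C$-Lipschitz function of the position of its parent.
\item The $j$-blocks that have an address cover measure $1-O(n_j^{-c})$.
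\end{enumerate}
A $j$-block is \emph{coded} if it and all its ancestors have addresses. The sequence of these addresses is its \emph{code}, a point of $\Omega_j=\prod_{i\ge j}\mathcal A_i$. Let $P_j$ be the uniform product measure on $\Omega_j$.

\begin{lemma}\label{lem:code}
The coding of $j$-blocks is injective. It takes $n_j\nu_j$ to the restriction of $P_j$ to the set of codes, and this set has measure $1-O(n_j^{-c})$.
\end{lemma}

\begin{proof}
Two $j$-blocks with the same code have the same type, and so do their ancestors of each level $i$. By (b), their positions differ by $O(C^{i-j}\epsilon_i)$, which tends to $0$. This proves injectivity.

The $j$-blocks with given addresses at levels $j,\dots,i-1$ inject into the $i$-blocks. So their $n_j\nu_j$-measure is at most $n_j/n_i$, which is the $P_j$-measure of the corresponding cylinder. Hence the image of $n_j\nu_j$ has a density $\phi_j\le1$ with respect to $P_j$. By (c), $\int\phi_j\,dP_j=1-O(n_j^{-c})$. By (b) and the invariance of the transverse measure, $\phi_j(w)=\phi_i(w_i,w_{i+1},\dots)$ for $P_j$-almost every code $w$ and every $i\geq j$. The right side tends to $1$ in $L^1(P_j)$. So $\phi_j=1$ almost everywhere on the set of codes.
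\end{proof}

The suspension of the dyadic odometer has canonical $j$-blocks of length $n_j$. If we address them in order, each lies in the window named by its address, and Lemma \ref{lem:code} holds trivially.

\subsection{Proof of Proposition \ref{prop:flex}}
Call a $j$-block of either flow \emph{common} if it is coded and its code also occurs in the other flow. By Lemma \ref{lem:code}, the common $j$-blocks of the two flows are paired by a bijection that preserves transverse measure, and they cover measure $1-O(n_j^{-c})$. Paired blocks have paired parents and lie in corresponding windows.

Define $\psi$ on common $0$-blocks by translation. Suppose it is defined on common $j$-blocks. In corresponding windows of paired $(j+1)$-blocks, the complements of the common $j$-blocks have equal length. Extend $\psi$ by the increasing, length preserving map between these complements. By the Borel--Cantelli lemma, almost every point lies, for all large $j$, in a common $j$-block at distance more than $m_j=n_j/j^2$ from its ends. So the common blocks exhaust almost every orbit, and $\psi$ is a measure preserving orbit equivalence. The construction is symmetric, so it is enough to prove the estimates in one direction.

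\emph{Integrability.} In each common $(j+1)$-block, mark the endpoints of the windows, the endpoints of the common $j$-blocks, and the discontinuities of the increasing maps. These $O(n_{j+1}/n_j)$ points are the cuts of level $j$. Let $|t|\le1$. If the segment from $x$ to $u_tx$ contains no cut, then $\alpha(t,x)=t$. If its highest cut has level $j$, then it lies in a single common $(j+1)$-block, so $|\alpha(t,x)|\le n_{j+1}$. This event has probability $O(1/n_j)$. Hence
\[\int|\alpha(t,x)|^{1/\theta}d\mu_1\lesssim1+\sum_j\frac{n_{j+1}^{1/\theta}}{n_j}<\infty.\]

\emph{Distortion.} Let $K$ be the set of $x$ such that, for all $j\ge j_0$, both $x$ and $\psi(x)$ lie in common $j$-blocks at distance more than $m_j$ from their ends. Its measure tends to $1$ as $j_0\to\infty$. Since $\psi$ respects windows,
\[\omega_K(r),\ \bo_K(r)\le3\max(r,D_j)\qquad\text{for }r\le m_{j+1},\ j\ge j_0.\]
In particular, $\omega_K(r)\le r^{\theta_1+o(1)}$. Let $m_j<r\le m_{j+1}$ with $j$ large, and put $r_1=r^{\kappa/2}\bo_K(r)$. If $r\le D_j$, then $r_1\le3D_j^{1+\kappa/2}\le m_{j+1}$, so $\omega_K(r_1)\le9D_j^{1+\kappa/2}$. If $r>D_j$, then $r_1\le3r^{1+\kappa/2}$. In both cases $\omega_K(r_1)\le r^{\theta_1(1+\kappa)}\le r^\theta$.\qed

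\subsection{Proofs of Theorems \ref{thm:main}(2), \ref{thm:Lp} and \ref{thm:LK}}
Theorem \ref{thm:main}(2) is Proposition \ref{prop:flex} with $\zeta_1=\zeta_2=1$. The first part of Theorem \ref{thm:Lp} follows from Theorem \ref{thm:main} and Lemma \ref{lem:Lp}. For the second part, Proposition \ref{prop:NR} shows that both flows are $\theta'$-nonrecurrent for some $\theta'>1$. By Proposition \ref{prop:rigid} we may take $p_1=\theta'^{-1/2}$, and Proposition \ref{prop:flex} provides $p_0$.

In Theorem \ref{thm:LK}, the infimum is at most $h$ by Proposition \ref{prop:flex}, since the suspended odometer is loosely Kronecker. Suppose that it is less than $h$. Horocycle flows are loosely Kronecker \cite{R1}. So by Lemma \ref{lem:Lp} there is an orbit equivalence of distortion less than $h$ onto a horocycle flow. Proposition \ref{prop:NR} and Lemma \ref{lem:N} then give a continuous injection of $N/U$ into a one-dimensional Lie group. This is impossible, because $\operatorname{Lie}N$ contains $E$, $A$ and the highest weight vectors of $\mf r\neq0$.\qed

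\section{Relation to Kakutani equivalence and some examples}\label{sec:ex}

\subsection{Kakutani equivalence}
By Lemma \ref{lem:Lp}, Kakutani equivalences have distortion $1$. So Propositions \ref{prop:NR} and \ref{prop:rigid} contain the theorem of \cite{LW} for simple groups, which we have not used. For cocompact $\Gamma$, Ratner's Kakutani invariant equals $h-1$ \cite{KVW2}. For horocycle flows $h=1$, and the threshold coincides with the distortion of a Kakutani equivalence. This agrees with the absence of rigidity in that case \cite{R1}.

\subsection{Flows on quotients of $\PSL(d,\R)$}
Let $d\geq3$. If $E$ has rank one, then $\ad_E$ has one Jordan block of size $3$ and $2(d-2)$ blocks of size $2$, and its other blocks are trivial. So $h=2d-3$. If $E$ is a single Jordan block, then $\ad_E$ has blocks of sizes $3,5,\dots,2d-1$, and
\[h=\frac{d(d-1)(4d+1)}6-2.\]
For $d=3$ the two thresholds are $3$ and $11$. For any given $p>0$, once $d$ is large, every $L^p$ orbit equivalence between two of these flows is algebraic.

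\appendix
\section{General properties of orbit equivalences}\label{app}

\begin{lemma}\label{lem:Lp}
An $L^p$ orbit equivalence with $0<p\le1$ has distortion at most $p^{-2}$. A Kakutani equivalence has distortion $1$, and composing with it does not increase distortion.
\end{lemma}

\begin{proof}
For $t\ge0$, $k=\lfloor t\rfloor$ and $s\in[0,1]$, the cocycle identity gives
\[\alpha(t,x)=\alpha(s,x)+\sum_{i=0}^{k-1}\alpha(1,u_{s+i}x)-\alpha(s+k-t,u_tx).\]
Put $\Phi(x)=\int_{-1}^1|\alpha(s,x)|^pds$. Taking $p$-th powers and integrating over $s$, we get
\[|\alpha(t,x)|^p\le\Phi(x)+\Phi(u_tx)+\int_0^t|\alpha(1,u_sx)|^pds.\]
By the maximal inequality, $\omega_K(r)=O(r^{1/p})$ for sets $K$ of measure close to $1$. The same holds for $\bo_K$, and the first claim follows.

For a Kakutani equivalence, $\alpha(t,x)=\int_0^tJ(u_sx)\,ds$ with $J$ integrable, and likewise for the inverse. So $\omega_K$ and $\bo_K$ are $O(r)$ on large sets. Constant factors in \eqref{eq:dis} are absorbed by decreasing $\kappa_0$.
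\end{proof}

\begin{lemma}\label{lem:mod}
Let $\psi$ be an orbit equivalence, and write $\mu_2(\psi(B))=\int_BD\,d\mu_1$. Then $J/D$ is almost everywhere equal to a constant $\operatorname{mod}(\psi)$. This constant is multiplicative under composition, and it equals $1$ if $\psi$ maps each orbit to itself. For translation by $n\in N$, it is the factor by which $\Ad(n)$ scales $E$.
\end{lemma}

\begin{proof}
The measure $m_i=d\mu_i(x)\,dt$ on pairs $(x,y)=(x,u_tx)$ is symmetric in $x$ and $y$. The pullback of $m_2$ by $\psi\times\psi$ is $D(x)J(y)\,m_1$. So $D(x)J(y)=D(y)J(x)$, and $J/D$ is constant by ergodicity. If $\psi$ maps each orbit to itself, we may apply it to one coordinate at a time. By symmetry the pullback is then $J(x)J(y)\,m_1$, so $D=J$. The other assertions are immediate from the definition.
\end{proof}

\end{document}
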